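\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Frac}{Frac}

\title{Scattering diagrams and positivity for graph LP algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
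Lam and Pylyavskyy attached a Laurent phenomenon algebra to each directed graph and conjectured that its cluster monomials multiply with nonnegative structure constants.
We prove this conjecture for every directed graph, together with positivity of Laurent expansions in every cluster.
The proof puts explicit wall functions on the normal fan of the stellohedron and identifies the cluster monomials with theta functions.
On the braid fan, the same construction gives a positive straightening law for the matching polynomials of any weighted hypergraph, and in particular for the principal minors of a matrix.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper, we build scattering diagrams on two classical fans and use them to prove the positivity conjectures for graph LP algebras.
Laurent phenomenon algebras, or LP algebras, generalize cluster algebras by allowing exchange polynomials with any number of terms \cite{LP1}.
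A directed graph $\Gamma$ determines an LP algebra $\A_\Gamma$ with initial exchange polynomials $A_i+\sum_{i\to j}X_j$.
Lam and Pylyavskyy \cite{LP2} showed that its cluster variables are the $X_i$ and certain principal minors, and that its clusters are indexed by nested collections.
They conjectured that the cluster monomials form a basis, and that every monomial in the cluster variables is a nonnegative combination of them \cite[Conjecture~7.3]{LP2}.
The companion problem is Laurent positivity: every cluster variable should have nonnegative coefficients in every cluster.

The strongest earlier positivity results that we know of concern trees.
Banaian, Chepuri, Kelley and Zhang proved Laurent positivity for trees in a special family of clusters \cite{BCKZ1}, and treated further cluster variables using snake graphs \cite{BCKZ2}.
Dantas e Moura, Telekicherla Kandalam and Woodruff \cite{DTW} proved the basis statement for all graphs, and the nonnegativity of the structure constants for bidirected trees.
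Theorem~\ref{main} establishes both positivity statements for all directed graphs.
It also determines the cone of elements that are positive in every cluster.
The proof gives cancellation-free formulas for the Laurent coefficients and the structure constants.

Our strategy is taken from Reading's construction of Cambrian scattering diagrams \cite[Section~4]{Reading}.
Instead of completing a diagram order by order, Reading starts from a fan that is already understood combinatorially, writes a function on each codimension-one face, and checks the required properties by a recursion that descends to parabolic subgroups.
Cluster monomials can then be computed as path-ordered products or from broken lines.
We do the same with the braid fan and the stellohedral fan, with subsets of the vertex set in the role of parabolic subgroups.
The new feature is that our wall functions are not binomials.
They are built from cluster monomials on fewer vertices, and their positivity has to be proved along with the theorem itself.

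In Section~\ref{fan sec}, we prove a positivity criterion for scattering diagrams on a complete fan.
The broken lines used there come from \cite{CPS,GHKK}.
The results of \cite{GHKK}, and their extension to generalized cluster algebras in \cite{BLM}, concern wall functions that are series in one monomial, whereas ours involve monomials in many directions.
We therefore prove what we need from scratch.

In Section~\ref{hyper sec}, we apply the criterion to the braid fan.
The result, Theorem~\ref{hyper thm}, holds for arbitrary weighted hypergraphs, well beyond the setting of the conjecture.
In Section~\ref{graph sec}, we pass to the stellohedral fan and prove Theorem~\ref{main}.
The only outside result used is the description of the clusters of $\A_\Gamma$ in \cite{LP2}.

\section{Scattering diagrams on complete fans}\label{fan sec}

In this section, we isolate the part of the argument that does not depend on the choice of fan.
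Throughout, $\kk$ is a polynomial ring over $\ZZ$, and $\kk_+$ is the set of its elements with nonnegative coefficients.
We write $e_1,\ldots,e_n$ for the standard basis of $\ZZ^n$ and put $\one_I=\sum_{i\in I}e_i$.
Inequalities between vectors are coordinatewise, and $|m|=m_1+\cdots+m_n$.

\subsection{Charts and wall functions}
Fix a complete fan in $\RR^n$ consisting of finitely many rational polyhedral cones, which may contain lines.
Its maximal cones are \newword{chambers} and its codimension-one cones are \newword{walls}.
Fix also a field $\FF$ containing $\kk$.

A \newword{chart} for a chamber $C$ is a homomorphism $m\mapsto z_C^m$ from $\ZZ^n$ to $\FF^\times$ whose values are linearly independent over $\kk$.
Let $\Lambda_C$ be the $\kk$-span of these values.
For $u\in\Lambda_C$, write $u_C(m)$ for the coefficient of $z_C^m$.
We call $m$ an \newword{exponent} of $u$ if $u_C(m)\neq0$.

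A \newword{scattering diagram} on the fan is a choice of a chart for each chamber, subject to the following condition.
Suppose $C$ and $C'$ share a wall.
Let $\nu$ be the primitive integral linear functional that vanishes on the wall and is positive on the interior of $C'$.
Then there is an element $f=\sum_cf_c\,z_C^{-c}$ of $\Lambda_C$, in which every $c$ satisfies $c\ge0$ and $\nu(c)=0$, such that
\begin{equation}\label{cross}
z_{C'}^m=z_C^m\,f^{\nu(m)}\qquad\text{for all }m\in\ZZ^n.
\end{equation}
We call $f$ the \newword{wall function}.
It has the same expansion in both charts, and the condition is symmetric in $C$ and $C'$.
For $k\ge0$, we write $(f^k)_c$ for the coefficient of $z_C^{-c}$ in $f^k$.

Equation \eqref{cross} is the usual wall-crossing substitution.
The composite of these substitutions along a path is its path-ordered product.
It equals the change of chart between the two ends of the path, so the diagram is automatically consistent.

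Any two chambers containing a vector $m$ are joined by a sequence of chambers in which consecutive members share a wall containing $m$.
By \eqref{cross}, the element
\[\Theta_m=z_C^m\qquad(m\in C\cap\ZZ^n)\]
therefore does not depend on $C$.
Put $\U=\bigcap_C\Lambda_C$.

\begin{lemma}\label{recursion}
Let $C$, $C'$, $\nu$ and $f$ be as in \eqref{cross}.
If $u\in\U$ and $\nu(m)\ge0$, then
\begin{equation}\label{rec eq}
u_C(m)=\sum_c\bigl(f^{\nu(m)}\bigr)_c\;u_{C'}(m+c).
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be the subfield generated by $\kk$ and the $z_C^c$ with $\nu(c)=0$.
It contains $f$.
Choose $m_0$ with $\nu(m_0)=1$.
Then $x=z_C^{m_0}$ is transcendental over $K$, so the sum of the spaces $Kx^k$ is direct.
In either chart, the terms of $u$ whose exponents have $\nu=k$ add up to an element of $Kx^k$.
Hence
\[\sum_{\nu(m)=k}u_C(m)\,z_C^m=f^k\sum_{\nu(m)=k}u_{C'}(m)\,z_C^m\]
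for every $k$.
For $k\ge0$, expand $f^k$ and compare coefficients.
\end{proof}

In particular, $u_C(m)=u_{C'}(m)$ when $\nu(m)=0$.
So for $u\in\U$, the \newword{diagonal coefficient}
\[u\br{m}=u_C(m)\qquad(m\in C\cap\ZZ^n)\]
does not depend on $C$.
Only finitely many diagonal coefficients of $u$ are nonzero.

\subsection{Broken lines}
Let $p$ be a point in the interior of a chamber $C$, with coordinates linearly independent over $\QQ$.
A \newword{broken line} with endpoint $p$ is a piecewise linear path $\gamma:(-\infty,0]\to\RR^n$ with $\gamma(0)=p$ and the following properties.
\begin{enumerate}[(i)]
\item It meets walls finitely many times, always crossing transversely at a relative interior point.
\item Away from these crossings, it has locally constant velocity $-m$ with $m\in\ZZ^n$. We call $m$ the current exponent.
\item Suppose it reaches a wall with exponent $m$. Let $f$ be the wall function, and choose the sign of $\nu$ so that $\nu(m)>0$. Then it leaves the wall with exponent $m-c$, for some $c$ with $(f^{\nu(m)})_c\ne0$.
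\end{enumerate}
The \newword{weight} $\wt(\gamma)$ is the product of the coefficients $(f^{\nu(m)})_c$ over all crossings.
Write $d_\gamma$ for the initial exponent and $m_\gamma$ for the final exponent.

\begin{proposition}\label{broken}
For $u\in\U$ and $m\in\ZZ^n$, we have
\[u_C(m)=\sum_\gamma\wt(\gamma)\,u\br{d_\gamma},\]
where $\gamma$ runs over the broken lines with endpoint $p$ and $m_\gamma=m$.
The sum has finitely many nonzero terms.
\end{proposition}

\begin{proof}
We grow broken lines backwards from $p$.
At each stage, $u_C(m)$ will be a sum over partially constructed lines.
A partial line contributes its weight so far times $u_{C_1}(m_1)$, where $m_1$ is the exponent on its earliest segment and $C_1$ is the chamber containing that segment.
We start with $(C_1,m_1)=(C,m)$.

Extend the earliest segment backwards, that is, in the direction $m_1$.
If $m_1\in C_1$, the extension never meets a wall.
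The broken line is then complete, and $u_{C_1}(m_1)=u\br{m_1}$.
Otherwise, the extension leaves $C_1$ through a wall whose functional $\nu$ is negative on the interior of $C_1$ and has $\nu(m_1)>0$.
Now \eqref{rec eq} writes $u_{C_1}(m_1)$ as a finite sum over the permitted earlier exponents $m_1+c$, with the correct weights.
Since $\nu(m_1+c)=\nu(m_1)$, each new segment enters the neighboring chamber.

Every crossing point lies in only one rational hyperplane through the origin, and hence in the relative interior of a wall.
Indeed, the first crossing point is the image of $p$ under a rational projection onto a hyperplane.
Each later one is the image of its predecessor under a rational linear isomorphism between two hyperplanes, namely projection along a vector transverse to both.

Finally, choose $D$ such that every exponent $m'$ of $u$ in every chart has $|m'|\le D$.
We may discard a partial line once $|m_1|>D$.
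Its contribution is zero, and every completion $\gamma$ of it has $d_\gamma\ge m_1$, so $u\br{d_\gamma}=0$.
A step with $c\ne0$ increases $|m_1|$.
Steps with $c=0$ continue a straight line, which visits each chamber at most once.
So the process terminates.
\end{proof}

\subsection{A positivity criterion}
Consider the following conditions on a scattering diagram.
\begin{enumerate}[(a)]
\item $\Theta_d\in\U$ for all $d\in\ZZ^n$.
\item $\Theta_d\br{m}=0$ whenever $m\ne d$.
\item Every wall function has coefficients in $\kk_+$.
\end{enumerate}

\begin{theorem}\label{criterion}
Suppose that \textup{(a)}, \textup{(b)} and \textup{(c)} hold.
\begin{enumerate}[\rm(i)]
\item The $\Theta_d$ form a $\kk$-basis of $\U$, and $u=\sum_du\br{d}\,\Theta_d$ for all $u\in\U$.
\item Each $\Theta_d$ is a theta function. That is, for $C$ and $p$ as above,
\begin{equation}\label{theta}
\Theta_d=\sum_\gamma\wt(\gamma)\,z_C^{m_\gamma},
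\end{equation}
summed over the broken lines with endpoint $p$ and $d_\gamma=d$.
In particular, $\Theta_d$ has coefficients in $\kk_+$ in every chart.
\item An element of $\U$ has coefficients in $\kk_+$ in every chart if and only if it is a $\kk_+$-linear combination of the $\Theta_d$.
\item Every product of the $\Theta_d$ is a $\kk_+$-linear combination of the $\Theta_d$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly $\Theta_d\br d=1$, so (b) shows that the $\Theta_d$ are linearly independent.
For $u\in\U$, all diagonal coefficients of $u-\sum_du\br d\Theta_d$ vanish.
By Proposition~\ref{broken}, this element is zero, which proves (i).

Taking $u=\Theta_d$ in Proposition~\ref{broken} gives \eqref{theta}, and the weights lie in $\kk_+$ by (c).
This proves (ii).
In (iii), the ``if'' direction follows from (ii).
The ``only if'' direction follows from (i), because each $u\br d$ is a coefficient of $u$ in some chart.
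Finally, (ii) and (iii) imply (iv).
\end{proof}

Parts (i) and (ii) also give a formula for the structure constants.
Choose $p$ in a chamber containing $m$.
The coefficient of $\Theta_m$ in $\Theta_d\Theta_{d'}$ is then $\sum\wt(\gamma)\wt(\gamma')$, summed over pairs of broken lines with endpoint $p$, initial exponents $d$ and $d'$, and $m_\gamma+m_{\gamma'}=m$.

\begin{remark}
The ingredients of Theorem~\ref{criterion} have counterparts for cluster algebras.
Lemma~\ref{recursion} is the comparison of coefficients across one exchange that underlies \cite{SZ,LLZ}.
Condition (b) is a form of the proper Laurent monomial property of \cite{CL}, and (iii) corresponds to the atomicity of theta bases \cite{Mandel}.
Wall functions in several variables appear in \cite{GHS}.
In \cite{Reading}, the Cambrian diagram is recognized as the cluster scattering diagram by showing that its noninitial walls are outgoing.
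Here (b) takes the place of that step.
\end{remark}

\section{Scattering diagrams of hypergraphs}\label{hyper sec}

We now apply the criterion to the braid fan.
The wall functions are determined by matching polynomials on fewer vertices, which makes an induction possible.

\subsection{Matching polynomials}
Let $V=\{1,\ldots,n\}$.
A \newword{block} is a subset of $V$ with at least two elements.
Fix an arbitrary weight $t_B\in\kk_+$ for each block $B$, and let $y_1,\ldots,y_n$ be indeterminates over $\kk$.
For $I\subseteq V$, the \newword{matching polynomial} is
\[Y_I=\sum_{\{B_1,\ldots,B_k\}}(-1)^k\,t_{B_1}\cdots t_{B_k}\prod_{i\in I\setminus(B_1\cup\cdots\cup B_k)}y_i,\]
summed over all sets of pairwise disjoint blocks contained in $I$, including the empty set.
In particular, $Y_\varnothing=1$.
We abbreviate $T\cup\{i\}$ to $Ti$.
Sorting the terms by the block that contains $i$, if there is one, gives
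\begin{equation}\label{Y rec}
Y_{Ti}=y_iY_T-\sum_{i\in B\subseteq Ti}t_B\,Y_{T\setminus B}\qquad(i\notin T).
\end{equation}

\begin{example}\label{det ex}
Let $L$ be the matrix with diagonal entries $y_i$ and off-diagonal entries $-w_{ij}$, where $w_{ij}\in\kk_+$.
Give a directed path or cycle the product of the weights $w_{ij}$ of its edges.
Let $t_B$ be the total weight of the directed cycles that visit each element of $B$ once and visit no other vertex.
Decomposing permutations into cycles shows that $Y_I$ is the principal minor $\det L_I$.
\end{example}

The chambers of the \newword{braid fan} are the cones $C_\sigma=\{p:p_{s_1}\ge\cdots\ge p_{s_n}\}$, one for each ordering $\sigma=(s_1,\ldots,s_n)$ of $V$.
Put $S_k=\{s_1,\ldots,s_k\}$ and
\begin{equation}\label{braid chart}
z_\sigma^m=\prod_{k=1}^n\bigl(Y_{S_k}/Y_{S_{k-1}}\bigr)^{m_{s_k}}.
\end{equation}
These are exactly the Laurent monomials in $Y_{S_1},\ldots,Y_{S_n}$, and $Y_V$ occurs in $z_\sigma^m$ to the power $m_{s_n}$.
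Taking $\sigma$ with $d\in C_\sigma$, we find
\begin{equation}\label{braid Theta}
\Theta_d=\prod_{k\ge1}Y_{\{i\,:\,d_i\ge k\}}\quad\text{for }d\ge0,\qquad\Theta_{d+\one_V}=Y_V\,\Theta_d\quad\text{for all }d.
\end{equation}

The rest of the section is devoted to the following theorem.

\begin{theorem}\label{hyper thm}
The maps \eqref{braid chart} form a scattering diagram on the braid fan that satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}.
Moreover, if $I_1,\ldots,I_r\subseteq V$ and $d=\one_{I_1}+\cdots+\one_{I_r}$, then
\begin{equation}\label{straighten}
Y_{I_1}\cdots Y_{I_r}-\Theta_d
\end{equation}
is a $\kk_+$-linear combination of the $\Theta_m$ with $0\le m\le d$ and $m\ne d$.
\end{theorem}

We construct the diagram in Proposition~\ref{braid scat} and verify (b) in Proposition~\ref{braid b}.
Condition (c) and the last assertion are then proved together.

\subsection{The braid scattering diagram}

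\begin{lemma}\label{braid lemma}
Each map \eqref{braid chart} is a chart, and it has the following properties.
\begin{enumerate}[\rm(i)]
\item Every polynomial in $y_{s_1},\ldots,y_{s_k}$ is a Laurent polynomial over $\kk$ in $Y_{S_1},\ldots,Y_{S_k}$ with no negative power of $Y_{S_k}$.
\item If a polynomial has degree at most $d_i$ in $y_i$ for every $i$, then all its exponents $m$ satisfy $m\le d$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Y rec},
\[y_{s_k}=\frac{Y_{S_k}}{Y_{S_{k-1}}}+\frac{G_k}{Y_{S_{k-1}}},\]
where $G_k$ is a polynomial in $y_{s_1},\ldots,y_{s_{k-1}}$ of degree at most one in each variable.
Induction on $k$ gives (i).
Thus the $n$ elements $Y_{S_k}$ generate $\Frac(\kk)(y_1,\ldots,y_n)$, so they are algebraically independent, and \eqref{braid chart} is a chart.

For (ii), it suffices to show that all exponents of $y_{s_k}$ are $\le e_{s_k}$.
The first term of the display has exponent $e_{s_k}$.
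By induction, the exponents of $G_k$ are $\le\one_{S_{k-1}}$, so those of the second term are $\le0$.
\end{proof}

Lemma~\ref{braid lemma}(i) and \eqref{braid Theta} give condition (a).
They also give a compatibility that we use repeatedly.
A polynomial in the variables indexed by $S_k$ has the same expansion in the chart $z_\sigma$ as in the chart for the vertex set $S_k$ with ordering $(s_1,\ldots,s_k)$.

\begin{proposition}\label{braid scat}
The charts \eqref{braid chart} form a scattering diagram.
If $\sigma'$ is obtained from $\sigma$ by swapping $s_k=i$ and $s_{k+1}=j$, and $T=S_{k-1}$, then the wall function is $1+\Delta/(Y_TY_{Tij})$, where
\begin{equation}\label{Delta}
\begin{split}
\Delta={}&\sum_{B''}t_{B''}\,Y_TY_{T\setminus B''}
+\sum_{B\cap B'\ne\varnothing}t_Bt_{B'}\,Y_{T\setminus B}Y_{T\setminus B'}\\
&+\sum_{B\cap B'=\varnothing}t_Bt_{B'}\bigl(Y_{T\setminus B}Y_{T\setminus B'}-Y_TY_{T\setminus(B\cup B')}\bigr).
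\end{split}
\end{equation}
Here $B$, $B'$ and $B''$ run over the blocks with $i\in B\subseteq Ti$, with $j\in B'\subseteq Tj$, and with $\{i,j\}\subseteq B''\subseteq Tij$, respectively.
\end{proposition}

\begin{proof}
Directly from \eqref{braid chart}, equation \eqref{cross} holds with $\nu(m)=m_j-m_i$ and $f=Y_{Ti}Y_{Tj}/(Y_TY_{Tij})$.
Sorting the terms of $Y_{Tij}$ by the blocks containing $i$ and $j$ gives
\begin{align*}
Y_{Tij}={}&y_iy_jY_T-y_j\sum_Bt_BY_{T\setminus B}-y_i\sum_{B'}t_{B'}Y_{T\setminus B'}\\
&+\sum_{B\cap B'=\varnothing}t_Bt_{B'}Y_{T\setminus(B\cup B')}-\sum_{B''}t_{B''}Y_{T\setminus B''}.
\end{align*}
Together with \eqref{Y rec}, this yields $Y_{Ti}Y_{Tj}-Y_TY_{Tij}=\Delta$.

The polynomial $\Delta$ involves only the variables indexed by $T$, each to degree at most two.
By Lemma~\ref{braid lemma}, its exponents are supported on $T$ and are $\le2\cdot\one_T$.
So every exponent of $\Delta/(Y_TY_{Tij})$ has the form $-c$ with $c\ge0$ and $c_i=c_j=1$.
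\end{proof}

\begin{proposition}\label{braid b}
The braid scattering diagram satisfies \textup{(b)}.
\end{proposition}

\begin{proof}
We use induction on $n$, the case $n\le1$ being trivial.
Suppose $\Theta_d\br m\ne0$.
Multiplying by a power of $Y_V$ shifts $d$ and $m$ by the same multiple of $\one_V$.
So we may assume that $d\ge0$ and that $d_j=0$ for some $j$.
Then $\Theta_d$ is a polynomial in the $y_i$ with $i\ne j$.

Take a chamber $C_\sigma$ containing $m$.
Lemma~\ref{braid lemma}(ii) gives $m\le d$.
The power of $Y_V$ in $z_\sigma^m$ is $\min_im_i$, and this is nonnegative by Lemma~\ref{braid lemma}(i).
Hence $m_j=0=\min_im_i$, and we may choose $\sigma$ to end with $j$.

The expansion of $\Theta_d$ in this chart is its expansion for the vertex set $V\setminus\{j\}$.
The restriction of $m$ lies in the corresponding chamber for $V\setminus\{j\}$.
By induction, $m$ and $d$ agree on $V\setminus\{j\}$, so $m=d$.
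\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyper thm}]
It remains to prove (c) and the assertion about \eqref{straighten}.
Assume that the whole theorem holds for smaller vertex sets.

Consider a wall as in Proposition~\ref{braid scat}.
We claim that $\Delta$ has coefficients in $\kk_+$ in the chart for the vertex set $T$ with ordering $(s_1,\ldots,s_{k-1})$.
Each $Y_I$ with $I\subseteq T$ equals $\Theta_{\one_I}$, so it has coefficients in $\kk_+$ by induction and Theorem~\ref{criterion}(ii).
This takes care of the first two sums in \eqref{Delta}.

In the third sum, $B$ and $B'$ are disjoint.
The sets $T\setminus B$ and $T\setminus B'$ therefore have union $T$ and intersection $T\setminus(B\cup B')$.
So the expression in parentheses is an instance of \eqref{straighten} for the vertex set $T$.
By induction it is a $\kk_+$-linear combination of the $\Theta_m$, and these have coefficients in $\kk_+$.
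This proves the claim, and with it (c).

Theorem~\ref{criterion} now applies to $V$.
For $m\ge0$, the polynomial $\Theta_m$ equals $y^m$ plus a combination of monomials that properly divide $y^m$.
Likewise, $Y_{I_1}\cdots Y_{I_r}$ equals $y^d$ plus a combination of monomials that properly divide $y^d$.
By triangularity, \eqref{straighten} is a $\kk$-linear combination of the $\Theta_m$ with $0\le m\le d$ and $m\ne d$.
Its coefficients lie in $\kk_+$ by parts (i) and (iv) of Theorem~\ref{criterion}.
\end{proof}

\begin{example}
Take $n=3$ and all $w_{ij}=1$ in Example~\ref{det ex}.
The two-element blocks have weight $1$, and $V$ has weight $2$.
We expand $Y_{23}=\Theta_{(0,1,1)}$ in the chart for $(1,2,3)$ by a path-ordered product.

The wall between $(2,3,1)$ and $(2,1,3)$ has $\Delta=(Y_2+1)^2$.
Crossing it produces the exponents $(0,1,1)$, $(-1,1,0)$, $(-1,0,0)$ and $(-1,-1,0)$, with coefficients $1$, $1$, $2$ and $1$.
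The wall between $(2,1,3)$ and $(1,2,3)$ has function $f=1+Y_{12}^{-1}$, and $m_2-m_1$ takes the values $1$, $2$, $1$ and $0$ on these exponents.
Therefore
\[Y_{23}=\frac{Y_{123}}{Y_1}\,f+\frac{Y_{12}}{Y_1^2}\,f^2+\frac2{Y_1}\,f+\frac1{Y_{12}}.\]
\end{example}

\begin{remark}
In Example~\ref{det ex}, take the $w_{ij}$ to be indeterminates.
Theorem~\ref{hyper thm} then writes
\[\det L_I\det L_J-\det L_{I\cup J}\det L_{I\cap J}\]
as a polynomial with nonnegative integer coefficients in the $w_{ij}$ and the principal minors of $L$.
This is an algebraic strengthening of the Koteljanskii inequality for $M$-matrices.
For general blocks and $y_i=1$, the $Y_I$ are partition functions of a hard-core lattice gas at negative fugacity, whose positivity and correlation inequalities are studied in \cite{SS}.
When all blocks of nonzero weight have two elements, \eqref{Delta} plays the role of the Christoffel--Darboux identity of Heilmann and Lieb \cite{HL}.
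\end{remark}

\section{Scattering diagrams of directed graphs}\label{graph sec}

We now bring in the variables $X_i$.
This replaces the braid fan by the stellohedral fan and adds a second kind of wall.

\subsection{Graph LP algebras}
Let $\Gamma$ be a directed graph on $V$ without loops.
Put $w_{ij}=1$ if $i\to j$ is an edge, and $w_{ij}=0$ otherwise.
Let $\kk=\ZZ[A_1,\ldots,A_n]$ and $\FF=\Frac(\kk)(X_1,\ldots,X_n)$, and define
\begin{equation}\label{y def}
y_i=\frac{A_i+\sum_jw_{ij}X_j}{X_i}.
\end{equation}
Let $L$ and $Y_I=\det L_I$ be as in Example~\ref{det ex}.
Then \eqref{y def} says that $LX=A$, where $X$ and $A$ are column vectors.

The $X_i$ and $y_i$ together generate $\FF$, which has transcendence degree $2n$ over $\QQ$.
So the $y_i$ are algebraically independent over $\QQ$.
Thus Section~\ref{hyper sec} applies, with coefficient ring $\ZZ$, to every subset of $V$.

A subset of $V$ is \newword{strongly connected} if the subgraph that it induces is strongly connected.
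A collection $\N$ of nonempty strongly connected subsets is \newword{nested} if it satisfies two conditions.
Any two members are disjoint or comparable, and any pairwise disjoint members are the strongly connected components of their union.

We use the following description of the graph LP algebra $\A_\Gamma$, due to Lam and Pylyavskyy \cite[Theorem~1.1]{LP2}.
Its cluster variables are the $X_i$ and the $Y_I$ with $I$ strongly connected.
Its clusters are the $n$-element sets
\[\{Y_I:I\in\N\}\cup\{X_j:j\notin S\},\]
where $S\subseteq V$ and $\N$ is a maximal nested collection of subsets of $S$.
In particular, $\A_\Gamma=\kk[X_1,\ldots,X_n,y_1,\ldots,y_n]$.
A \newword{cluster monomial} is a product of nonnegative powers of the variables in one cluster.

\begin{theorem}\label{main}
Let $\Gamma$ be any directed graph without loops, and let $\kk_+=\ZZ_{\ge0}[A_1,\ldots,A_n]$.
\begin{enumerate}[\rm(i)]
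\item Every cluster variable of $\A_\Gamma$ is a Laurent polynomial with coefficients in $\kk_+$ in every cluster.
\item The cluster monomials form a $\kk$-basis of $\A_\Gamma$, and every monomial in the cluster variables is a $\kk_+$-linear combination of cluster monomials.
\item An element of $\FF$ is a Laurent polynomial with coefficients in $\kk_+$ in every cluster if and only if it is a $\kk_+$-linear combination of cluster monomials.
\end{enumerate}
\end{theorem}

Part (ii) is \cite[Conjecture~7.3]{LP2}, and its first half is the theorem of \cite{DTW}.
We construct a scattering diagram and check (a), (b) and (c) in Propositions~\ref{stell scat} and~\ref{stell b}.
Proposition~\ref{dictionary} then matches its charts with the clusters.

\subsection{The stellohedral scattering diagram}
Let $\sigma=(s_1,\ldots,s_r)$ now be any sequence of distinct vertices, with $0\le r\le n$.
Put $S_k=\{s_1,\ldots,s_k\}$ and $S=S_r$.
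The cones
\[C_\sigma=\{p:p_{s_1}\ge\cdots\ge p_{s_r}\ge0\text{ and }p_j\le0\text{ for }j\notin S\}\]
are the chambers of a complete fan, the normal fan of the stellohedron \cite{PRW}.
Two chambers share a wall exactly when their sequences differ by swapping two consecutive entries, or by appending one entry.
Define
\begin{equation}\label{stell chart}
z_\sigma^m=\prod_{k=1}^r\bigl(Y_{S_k}/Y_{S_{k-1}}\bigr)^{m_{s_k}}\prod_{j\notin S}X_j^{-m_j}.
\end{equation}
Writing $[x]_+$ for $\max(x,0)$, we have
\begin{equation}\label{stell Theta}
\Theta_d=\prod_{k\ge1}Y_{\{i\,:\,d_i\ge k\}}\prod_{i\in V}X_i^{[-d_i]_+}.
\end{equation}

The one additional identity that we need is Cramer's rule.
For $i\in S\subseteq V$,
\begin{equation}\label{cramer}
X_iY_S=\sum_{\pi}w(\pi)\,Y_{S\setminus\pi}\Bigl(A_{\ell}+\sum_{j\notin S}w_{\ell j}X_j\Bigr).
\end{equation}
Here $\pi$ runs over the self-avoiding directed paths in $S$ that start at $i$, including the path with no edges.
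The last vertex of $\pi$ is $\ell$, its weight is $w(\pi)$, and $S\setminus\pi$ is $S$ with the vertices of $\pi$ removed.

To see this, note that the rows of $LX=A$ indexed by $S$ form a linear system with matrix $L_S$.
Its right side in row $\ell$ is the expression in parentheses.
The cofactor of the $(\ell,i)$ entry of $L_S$ is $\sum_\pi w(\pi)Y_{S\setminus\pi}$, summed over the paths from $i$ to $\ell$.
Indeed, a permutation using that entry has a cycle that closes up such a path.
If the path has $k$ edges, then the sign $(-1)^k$ of the cycle cancels the signs of the $k$ entries along the path.

For fixed $\sigma$, let $\delta(m)=-\sum_{j\notin S}m_j$.
This is the total degree of $z_\sigma^m$ in the variables $X_j$ with $j\notin S$.

\begin{lemma}\label{stell lemma}
Each map \eqref{stell chart} is a chart, and the span of its values contains $\A_\Gamma$.
Every exponent $m$ of $\Theta_d$ in this chart satisfies
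\[m\le d\qquad\text{and}\qquad\delta(m)\le\sum_i[-d_i]_+.\]
\end{lemma}

\begin{proof}
Lemma~\ref{braid lemma}, applied to the vertex set $S$, puts $y_i$ in the span for $i\in S$.
Then \eqref{cramer} puts $X_i$ in the span for $i\in S$, and \eqref{y def} does the same for $y_j$ with $j\notin S$.
So the span contains $\A_\Gamma$.
The $n$ elements $Y_{S_k}$ and $X_j$ appearing in \eqref{stell chart} therefore generate $\FF$ over $\Frac(\kk)$, so they are algebraically independent.

By \eqref{stell Theta}, it suffices to prove two bounds for each $i\in V$.
The exponents of $y_i$ should satisfy $m\le e_i$ and $\delta(m)\le0$.
The exponents of $X_i$ should satisfy $m\le-e_i$ and $\delta(m)\le1$.

For $y_i$ with $i\in S$, this is Lemma~\ref{braid lemma}.
For $X_j$ with $j\notin S$, it is clear.
For $X_i$ with $i\in S$, divide \eqref{cramer} by $Y_S$.
Every path $\pi$ contains $i$, so the exponents of $Y_{S\setminus\pi}/Y_S$ are $\le-e_i$ and have $\delta=0$.
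The factor in parentheses has exponents $\le0$ with $\delta\le1$.
Finally, for $y_j$ with $j\notin S$, the numerator in \eqref{y def} has exponents $\le0$ with $\delta\le1$, while $X_j^{-1}$ has exponent $e_j$ with $\delta=-1$.
\end{proof}

\begin{proposition}\label{stell scat}
The charts \eqref{stell chart} form a scattering diagram that satisfies \textup{(a)} and \textup{(c)}.
\end{proposition}

\begin{proof}
Suppose that $\sigma$ and $\sigma'$ differ by a swap.
Then the wall function is the one in Proposition~\ref{braid scat} for the vertex set $S$.
It has nonnegative coefficients by Theorem~\ref{hyper thm}.

Suppose instead that $\sigma'$ is obtained from $\sigma$ by appending $i$, and let $T$ be the set of entries of $\sigma$.
Then \eqref{cross} holds with $\nu(m)=m_i$ and $f=X_iY_{Ti}/Y_T$.
By \eqref{cramer},
\[f=\sum_\pi w(\pi)\,\frac{Y_{T\setminus\pi}}{Y_T}\Bigl(A_\ell+\sum_{j\notin Ti}w_{\ell j}X_j\Bigr),\]
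summed over the paths in $Ti$ that start at $i$.
By Lemma~\ref{braid lemma}, the exponents of $f$ are $\le0$ and have $i$th coordinate zero.
Each $Y_{T\setminus\pi}$ has nonnegative coefficients by Theorems~\ref{hyper thm} and~\ref{criterion}(ii), applied to the vertex set $T$.
So $f$ has coefficients in $\kk_+$.

Condition (a) holds because $\Theta_d\in\A_\Gamma\subseteq\U$ by Lemma~\ref{stell lemma}.
\end{proof}

\begin{proposition}\label{stell b}
The stellohedral scattering diagram satisfies \textup{(b)}.
\end{proposition}

\begin{proof}
Suppose $\Theta_d\br m\ne0$.
Let $\sigma$ list the elements of $S=\{i:m_i\ge0\}$ in weakly decreasing order of $m_i$, so that $m\in C_\sigma$.
By Lemma~\ref{stell lemma},
\[\sum_i[-m_i]_+=\delta(m)\le\sum_i[-d_i]_+.\]
The same lemma gives $m\le d$, so $[-m_i]_+\ge[-d_i]_+$ for each $i$.
Hence equality holds for each $i$.
It follows that $d_j=m_j$ for $j\notin S$, and that $d_i\ge0$ for $i\in S$.

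Now $\Theta_d$ is the monomial $\prod_{j\notin S}X_j^{-m_j}$ times the element \eqref{braid Theta} for the vertex set $S$ and the vector $d|_S$.
So $\Theta_d\br m$ is the diagonal coefficient of that element at $m|_S$.
Proposition~\ref{braid b} gives $m|_S=d|_S$, and thus $m=d$.
\end{proof}

\subsection{Nested collections}
Different sequences $\sigma$ may give the same cluster.
Thus the clusters correspond to a coarsening of the stellohedral fan, much as the clusters in \cite{Reading} correspond to a coarsening of the Coxeter fan.

\begin{proposition}\label{dictionary}
For each $\sigma$, the elements $z_\sigma^m$ are exactly the Laurent monomials in a cluster of $\A_\Gamma$, and every cluster arises in this way.
The elements $\Theta_d$ are exactly the cluster monomials.
\end{proposition}

\begin{proof}
The matrix $L_I$ is block triangular with respect to the strongly connected components of $I$.
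So $Y_I$ is the product of the $Y_J$ over these components $J$.

In a nested collection, no member is the union of smaller members.
So each member has a \emph{private} vertex, one that lies in no smaller member, and different members have different private vertices.
Hence a nested collection of subsets of $S$ has at most $|S|$ members.

Given $\sigma$, let $I_k$ be the strongly connected component of $s_k$ in $S_k$.
For $k<l$, the set $I_k$ is contained in $I_l$ or disjoint from it.
Among pairwise disjoint sets $I_k$, the one of largest index is a component of their union, and by induction so are the others.
Thus $\{I_1,\ldots,I_r\}$ is nested, and it is maximal because it has $|S|$ members.

A component of $S_k$ whose last vertex is $s_l$ equals $I_l$.
So $Y_{S_k}$ is $Y_{I_k}$ times a product of $Y_{I_l}$ with $l<k$.
This unitriangular change of variables proves the first assertion.
It also shows that each $\Theta_d$ is a cluster monomial.

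Conversely, take a cluster, given by $S$ and $\N$.
Then $\N$ has $|S|$ members, so each member has exactly one private vertex, and each vertex of $S$ is private to one member.
List the members in an order that extends inclusion, and let $s_k$ be the private vertex of the $k$th member.
Then $S_k$ is the union of the first $k$ members, and its components are the maximal ones among them.
So the $k$th member is $I_k$, and the cluster arises from $\sigma$.

Finally, take a cluster monomial $\prod_IY_I^{k_I}\prod_jX_j^{k_j}$ and put $d=\sum_Ik_I\one_I-\sum_jk_je_j$.
For $k\ge1$, the set $\{i:d_i\ge k\}$ is a union of members of $\N$.
A member $I$ is one of its components exactly when
\[\sum_{J\supsetneq I}k_J<k\le\sum_{J\supseteq I}k_J.\]
This holds for exactly $k_I$ values of $k$, so \eqref{stell Theta} shows that the monomial is $\Theta_d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
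By Propositions~\ref{stell scat} and~\ref{stell b}, Theorem~\ref{criterion} applies.
The $\Theta_d$ lie in $\A_\Gamma\subseteq\U$ and span $\U$, so $\U=\A_\Gamma$.
Proposition~\ref{dictionary} translates the conclusions of Theorem~\ref{criterion} into (i), (ii) and (iii).
\end{proof}

\begin{example}
Let $\Gamma$ have two vertices and both possible edges.
The fan has five walls, namely the rays through the vectors in the first row below.
The second row gives their functions.
\[\begin{array}{c|c|c|c|c}
-e_2&e_1&e_1+e_2&e_2&-e_1\\\hline
\rule{0pt}{11pt}A_1+z^{-e_2}&A_2+A_1z^{-e_1}&1+z^{-e_1-e_2}&A_1+A_2z^{-e_2}&A_2+z^{-e_1}
\end{array}\]
In the chart for $\sigma=(1,2)$, the cluster variable $X_1=\Theta_{-e_1}$ has the expansion
\[X_1=\frac{A_1}{Y_1}+\frac{A_1}{Y_1Y_{12}}+\frac{A_2}{Y_{12}}.\]
\end{example}

\begin{remark}
Only Proposition~\ref{dictionary} depends on the combinatorics of $\Gamma$.
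The other proofs apply unchanged when the $w_{ij}$ are indeterminates adjoined to the coefficient ring.
So there is one universal scattering diagram for each $n$, and the diagrams of all graphs on $n$ vertices are specializations of it.
\end{remark}

\begin{remark}
For general LP algebras, positivity of the initial exchange polynomials does not imply Laurent positivity.
Take
\[F_1=1+x_2+x_3,\qquad F_2=2+x_1+x_3,\qquad F_3=1+x_1+x_2^3.\]
Under the mutation rule of \cite{LP1}, mutation at $x_1$ substitutes $(1+x_2)/x_1'$ for $x_1$ in $F_3$ and removes the factor $1+x_2$.
The new exchange polynomial is $1+x_1'(1-x_2+x_2^2)$.
So the next mutation at $x_3$ produces a cluster variable with coefficients of both signs.
For graph LP algebras, it is the induction in Theorem~\ref{hyper thm} that rules this out.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCKZ1}
E.~Banaian, S.~Chepuri, E.~Kelley and S.~W.~Zhang,
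\emph{Rooted clusters for graph LP algebras}.
SIGMA \textbf{18} (2022), Paper No.~089.

\bibitem{BCKZ2}
E.~Banaian, S.~Chepuri, E.~Kelley and S.~W.~Zhang,
\emph{Snake graphs for graph LP algebras}.
Preprint, 2023.

\bibitem{BLM}
A.~Burcroff, K.~Lee and L.~Mou,
\emph{Scattering diagrams, tight gradings, and generalized positivity}.
arXiv:2409.15235.

\bibitem{CPS}
M.~Carl, M.~Pumperla and B.~Siebert,
\emph{A tropical view on Landau--Ginzburg models}.
Preprint, 2010.

\bibitem{CL}
G.~Cerulli Irelli and D.~Labardini-Fragoso,
\emph{Quivers with potentials associated to triangulated surfaces, Part III: tagged triangulations and cluster monomials}.
Compos. Math. \textbf{148} (2012).

\bibitem{DTW}
G.~Z.~Dantas e Moura, R.~C.~Telekicherla Kandalam and D.~Woodruff,
\emph{Cluster monomials in graph Laurent phenomenon algebras}.
Preprint, 2024.

\bibitem{GHKK}
M.~Gross, P.~Hacking, S.~Keel and M.~Kontsevich,
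\emph{Canonical bases for cluster algebras}.
J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{GHS}
M.~Gross, P.~Hacking and B.~Siebert,
\emph{Theta functions on varieties with effective anti-canonical class}.
Mem. Amer. Math. Soc. \textbf{278} (2022).

\bibitem{HL}
O.~J.~Heilmann and E.~H.~Lieb,
\emph{Theory of monomer-dimer systems}.
Comm. Math. Phys. \textbf{25} (1972).

\bibitem{LP1}
T.~Lam and P.~Pylyavskyy,
\emph{Laurent phenomenon algebras}.
Camb. J. Math. \textbf{4} (2016).

\bibitem{LP2}
T.~Lam and P.~Pylyavskyy,
\emph{Linear Laurent phenomenon algebras}.
Int. Math. Res. Not. IMRN (2016), no.~10.

\bibitem{LLZ}
K.~Lee, L.~Li and A.~Zelevinsky,
\emph{Greedy elements in rank $2$ cluster algebras}.
Selecta Math. (N.S.) \textbf{20} (2014).

\bibitem{Mandel}
T.~Mandel,
\emph{Theta bases are atomic}.
Compos. Math. \textbf{153} (2017).

\bibitem{PRW}
A.~Postnikov, V.~Reiner and L.~Williams,
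\emph{Faces of generalized permutohedra}.
Doc. Math. \textbf{13} (2008).

\bibitem{Reading}
N.~Reading,
\emph{A combinatorial approach to scattering diagrams}.
Algebr. Comb. \textbf{3} (2020). arXiv:1806.05094.

\bibitem{SS}
A.~D.~Scott and A.~D.~Sokal,
\emph{The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma}.
J. Stat. Phys. \textbf{118} (2005).

\bibitem{SZ}
P.~Sherman and A.~Zelevinsky,
\emph{Positivity and canonical bases in rank $2$ cluster algebras of finite and affine types}.
Mosc. Math. J. \textbf{4} (2004).

\end{thebibliography}

\end{document}
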